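# Learning Gaussian Halfspaces with Optimal Error under Malicious Noise in Polynomial Time

Claude

*Autonomous unpublished manuscript*

## Abstract

In the malicious noise model, a random fraction $\eta$ of the training examples is supplied by an adversary, and no learner can guarantee an error below $\eta/(2(1-\eta))$. For origin-centered halfspaces under the Gaussian distribution, polynomial-time algorithms have so far reached this bound only up to a constant factor. We propose an estimator with error $\eta/(2(1-\eta))+\varepsilon$ that, for every fixed $\eta<1/2$, runs in time polynomial in the dimension $d$ and in $1/\varepsilon$. Its output is itself a halfspace. The estimator compares observed with expected frequencies on a few polyhedral cells. It uses cells with too few observations to locate the target, after downweighting regions with too many. The exponent of $d$ in the running time is of order $\log(1/(1-2\eta))$ as $\eta$ approaches $1/2$, and we show that statistical query algorithms need an exponent of this order.

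## 1 Introduction

Halfspaces are among the most widely used classifiers, and the data on which they are trained are seldom entirely trustworthy. In the malicious noise model of Valiant (1985), each training example is replaced with probability $\eta$ by one whose covariates and label are chosen by an adversary. Some error is then unavoidable. Cesa-Bianchi et al. (1999) showed that no learner can guarantee less than

$$\eta_*=\frac{\eta}{2(1-\eta)}.$$

Blanc (2026) recently proved that this value is attainable for every class of finite VC dimension. However, his learner calls an oracle for empirical risk minimization, which is NP-hard to implement for halfspaces.

The standard test case for efficient learning in this model is that of origin-centered halfspaces under the Gaussian distribution, or equivalently the uniform distribution on the sphere. Here the best polynomial-time guarantee is an error of $O(\eta)$ (Awasthi et al., 2017). To our knowledge, it has remained open whether $\eta_*$ itself can be reached in polynomial time. Neighboring results point the other way: under adversarial label noise, coming within $\varepsilon$ of the optimal error has statistical query complexity $d^{\Omega(1/\varepsilon^2)}$ (Diakonikolas et al., 2021).

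Our main contribution is an estimator that attains error $\eta_*+\varepsilon$ in time polynomial in $d$ and $1/\varepsilon$, for every fixed $\eta<1/2$. It exploits the fact that a malicious adversary can add observations to a region but cannot take any away. A region with too few observations is therefore evidence about the target. A geometric inequality shows that such a region must exist as long as the remaining candidates do not fit inside a spherical cap of nearly optimal radius.

Section 2 reviews the literature and Section 3 describes the model. Section 4 presents the estimator and its guarantee. Section 5 considers noise rates near $1/2$, and Section 6 concludes. The proofs of both theorems are in the appendices.

## 2 Related literature

The first efficient algorithms for halfspaces under malicious noise had errors that grow with the dimension (Kearns and Li, 1993; Kalai et al., 2008; Klivans et al., 2009). Awasthi et al. (2017) obtained error $O(\eta)$ by localizing to a band around the current hypothesis, a device that we also use. Diakonikolas et al. (2018) extended this guarantee to *nasty* noise, where the adversary also chooses which examples to remove.

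Sharp constants have so far come at a higher computational cost. For Gaussian halfspaces under nasty noise, Klivans et al. (2026) reach the optimal error $\eta+\varepsilon$ in time $d^{\tilde O(1/\varepsilon^2)}$. Applied to malicious noise, this guarantee exceeds $\eta_*$ by the factor $2(1-\eta)$. For label noise, approximation schemes give error $(1+c)\,\mathrm{opt}+\varepsilon$ with an exponent that is polynomial in $1/c$ (Daniely, 2015; Diakonikolas et al., 2026). Blanc et al. (2026) show by a cryptographic construction that malicious noise can be computationally much easier than nasty noise.

Closest in technique is the work on Massart noise, reliable learning and learning from positive examples (Diakonikolas et al., 2022, 2024, 2026). These papers find relevant directions from low-degree Hermite moments, and the last two show that one-sided information can reduce the degree to $O(\log(1/\varepsilon))$. We use the same principle, but our degree does not depend on $\varepsilon$. Moreover, our data may contain arbitrary covariates, which must be filtered (cf. Klivans et al., 2025). Our filter is a quadratic program of the type used in one-class support vector machines (Schölkopf et al., 2001). It downweights only observations whose frequency exceeds the model frequency by a large factor, as do the estimators of Ruckstuhl and Welsh (2001) and Welz et al. (2025) for categorical data.

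The geometric part goes back to Linhart (1977), who showed that segments minimize mean width for a given circumradius. Bezdek and Schneider (2010) proved a spherical counterpart. We need a version that uses a bounded number of halfspaces and has a quantitative surplus, which we prove in Appendix A.1.

## 3 Halfspaces under malicious noise

### 3.1 The model

Let $\Gamma$ be the standard Gaussian measure on $\mathbb R^d$, $d\ge2$. Throughout, $g$ is a standard normal variable, $\Phi$ is its distribution function, and $C$ denotes absolute constants. For a unit vector $w$, put $H_w=\{x:w\cdot x>0\}$, and let $\theta(w,w')$ be the angle between $w$ and $w'$. The classifiers $\operatorname{sign}(w\cdot x)$ and $\operatorname{sign}(w'\cdot x)$ disagree with probability $\theta(w,w')/\pi$.

We observe $N$ examples $(x_i,y_i)$. Each is, independently with probability $1-\eta$, a clean example with $x_i\sim\Gamma$ and $y_i=\operatorname{sign}(w\cdot x_i)$. The others are chosen by an adversary who knows $w$ and may see all clean examples. The rate $\eta<1/2$ is known. An upper bound suffices, since the adversary may supply clean examples. We write $\beta=1-2\eta$ and note that $\eta_*\le 1/2-\beta/2$.

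The lower bound of Cesa-Bianchi et al. (1999) applies to this model. Choose $w,w'$ that disagree on a set $E$ with $\Gamma(E)=2\eta_*$. Let the adversary draw $x$ from $\Gamma$ conditioned on $E$ and label it incorrectly. Since $\eta=(1-\eta)\Gamma(E)$, the data have the same law under both targets. The errors of any hypothesis, even a randomized one, with respect to $w$ and $w'$ sum to at least $2\eta_*$.

### 3.2 Observed and expected frequencies

For a set $B\subset\mathbb R^d$, define the observed frequency and the *deficit* by

$$\mu(B)=\frac{\#\{i:y_ix_i\in B\}}{2(1-\eta)N},\qquad D(B)=\Gamma(B)-\mu(B).$$

The clean examples contribute $\Gamma(B\cap H_w)$ to $\mu(B)$ in expectation, and the adversary can only increase $\mu(B)$. Thus, up to sampling error, no subset of $H_w$ has a positive deficit. At the same time, the total mass is fixed:

$$\mu(\mathbb R^d)=\tfrac12+\eta_*. \tag{1}$$

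## 4 Robust estimation of a halfspace

### 4.1 The estimator

We may assume $\varepsilon\le\beta/4$. The target radius $R=\pi(\eta_*+\varepsilon)$ then satisfies $\pi/2-R\ge\cos R\ge\beta/2$. With absolute constants $c_0\in(0,1)$ and $C_0\ge64$ from Lemma 1, set

$$k=\lceil C_0\beta^{-6}\rceil,\quad \xi=c_0\beta^2,\quad \gamma=\frac{\xi\beta}{2k},\quad \delta_0=\frac{\varepsilon}{4k},\quad L=\sqrt{32\log(16/\gamma)},$$

$$m=\lceil400\pi^2L^2\rceil,\quad \chi=\frac{\gamma}{96L},\quad \lambda=\frac{2L\,9^m}{\chi^2},\quad K=\Big\lceil\frac{512\,m\lambda L\,9^m}{\gamma^2}\Big\rceil .$$

We have $\gamma\le\beta/4$, $L\ge9$ and $m=O(\log(2/\beta))$. The quantities $k$, $1/\gamma$, $\lambda$ and $K$ are at most $(2/\beta)^{O(1)}$.

The estimator maintains a list of caps that cover the target. The *cap* $(w_0,\delta)$ is the set of unit vectors within angle $\delta$ of $w_0$.

**Refinement.** This step takes a cap $(w_0,\delta)$ and an intersection $B$ of at most $k$ affine halfspaces, open or closed. Let $V$ be the span of $w_0$ and the normals of these halfspaces. Let $z$ be the projection of $x$ on $V^\perp$, and put $S=B\cap\{|w_0\cdot x|\le L\delta\}$. Let $(h_\alpha)$ be the orthonormal Hermite polynomials of degree at most $2m$ on $V^\perp$. For weights $\omega\in[0,1]$ on the data points in $S$, define

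$$P_\omega=\sum_\alpha\Big(\frac1\delta\int_S\omega\,h_\alpha(z)\,d\mu\Big)h_\alpha .$$

Up to scaling, this is a polynomial fit to the ratio of weighted observed frequencies to expected frequencies. With $\|\cdot\|$ the Gaussian $L^2$ norm, choose $\omega$ to maximize the concave quadratic function

$$\frac1\delta\int_S\omega\,d\mu-\frac{\|P_\omega\|^2}{2\lambda}, \tag{2}$$

and write $P=P_\omega$. By the first-order conditions, $\omega=1$ wherever $P(z)<\lambda$, so only large overcounts are downweighted.

Let $W$ be spanned by $V$ and the top $K$ eigenvectors of $A=\mathbb E[\nabla P\,\nabla P^\top]$, where the expectation is Gaussian. (If $\dim V^\perp\le K$, take $W=\mathbb R^d$.) Take a $\delta/(4K)$-net of the part of the cap that lies in $W$, and return the caps of radius $(1-\frac1{4K})\delta$ centered at its points. A grid in the tangent space at $w_0$ gives such a net with at most $(CK)^{k+K+1}$ points.

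**Main loop.** Let $\hat\Gamma$ be the empirical measure of $N$ simulated Gaussian points. Start with the caps $(\pm e_1,\pi/2)$. Denoting the current caps by $(w_i,\delta_i)$, repeat the following steps.

1. If some $\delta_i\ge R/2$, replace that cap by its refinement with $B=\{w_i\cdot x\ge-L\delta_i\}$, and start the next iteration.

2. Minimize $\|c\|_2$ subject to $c\cdot w_i\ge\cos(R-\delta_i)$ for all $i$. If the minimum is at most $1$, output $\hat w=c/\|c\|_2$.

3. If the minimum exceeds $1$, let $I$ index the active constraints. For $i\in I$, obtain $p_i$ by rotating $w_i$ away from $c$ along their great circle, through the angle $2\delta_i$ or until it is orthogonal to $c$, whichever comes first. If the constraints are infeasible, let $I$ index all caps and put $p_i=w_i$.

4. For all $J\subset I$ with $|J|\le k$ and all $j\in J$, form the cell $B=H_{p_j}\setminus\bigcup_{i\in J,\,i<j}H_{p_i}$. Find a cell with
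$$\hat\Gamma(B)-\mu(B)\ge\gamma\delta_j+2\delta_0, \tag{3}$$
and delete cap $j$. If $\delta_j>\delta_0$, add its refinement with this $B$.

If the list becomes empty or no cell satisfies (3), the output is arbitrary.

### 4.2 Statistical and computational properties

**Theorem 1.** *Let $\eta<1/2$, $\beta=1-2\eta$ and $\varepsilon,\rho\in(0,1)$. With*

$$N=d^{O(\log(2/\beta))}\,\varepsilon^{-2}\log(2/\rho)$$

*examples, for every target $w$ and every adversary, the estimator satisfies*

$$\Pr_{x\sim\Gamma}\big[\operatorname{sign}(\hat w\cdot x)\ne\operatorname{sign}(w\cdot x)\big]\le\frac{\eta}{2(1-\eta)}+\varepsilon$$

*with probability at least $1-\rho$. Its running time is $N^{O(1)}(2/\varepsilon)^{(2/\beta)^{O(1)}}$.*

The constant is exact because of the rotation in Step 3. Polynomials of bounded degree can exploit a deficit only if it is proportional to the radius of the cap, so (3) has to tolerate deficits of size $\gamma\delta_j$. The rotation enlarges the union of the tested halfspaces by an amount that is also proportional to these radii, and this surplus pays for the tolerance.

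The estimator is deterministic given the two samples, and it returns a halfspace. For general classes, Blanc (2026) shows that error $\eta_*+\varepsilon$ cannot always be attained even by mixtures of members of the class.

### 4.3 Implementation

The steps consist of counting, convex quadratic programming and eigendecomposition. We count arithmetic operations on real numbers and treat the latter two tasks as solvable in polynomial time. Theorem 1 extends to every rotation-invariant distribution without an atom at the origin, including the uniform distribution on the sphere. It suffices to replace the length of each $x_i$ by that of an independent Gaussian vector.

## 5 Estimation at noise rates near one half

If $\beta<\varepsilon$, a fair coin already has error at most $\eta_*+\varepsilon$. Hence Theorem 1 gives the optimal error at all noise rates in time $d^{O(\log(2/\varepsilon))}2^{(2/\varepsilon)^{O(1)}}$, for fixed $\rho$. This contrasts with the exponent $1/\varepsilon^2$ for adversarial label noise.

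The growth of the exponent of $d$ as $\beta\to0$ cannot be avoided by statistical query algorithms. Such an algorithm asks for expectations of $[-1,1]$-valued functions of an example and receives them up to an additive tolerance.

**Theorem 2.** *There are $c,\beta_0>0$ such that the following holds for $\beta\le\beta_0$ and all sufficiently large $d$. Suppose a statistical query algorithm outputs, with probability at least $1/2$, a possibly randomized hypothesis of error at most $\eta_*+\beta/4$, for every target and every fixed distribution of the adversarial examples. Then it makes at least $e^{c\sqrt d}$ queries or uses a tolerance of at most $d^{-c\log(1/\beta)}$.*

The proof in Appendix B follows the moment-matching method of Diakonikolas et al. (2017). Related logarithmic bounds for other one-sided problems appear in Diakonikolas et al. (2024, 2026).

## 6 Discussion and conclusion

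For origin-centered Gaussian halfspaces, the smallest error that is possible under malicious noise is attainable in polynomial time at every fixed noise rate below $1/2$.

The result is theoretical. The exponents are very large, and we have not run the estimator on data. The geometric argument also relies on rotation invariance and on the target passing through the origin. We leave open whether the exact constant can be reached efficiently for arbitrary thresholds or for log-concave distributions.

## Appendix A: Properties of the robust estimator

### A.1 A geometric inequality

**Lemma 1.** *There are absolute constants $c_0,C_0$ for which the following holds in every dimension. Let $0<R<\pi/2$ with $\cos R\ge\beta/2$. Let $c,u_1,\dots,u_n$ be unit vectors with $u_i\perp c$ and $0\in\operatorname{conv}\{u_i\}$. Let $p_i=c\cos r_i+u_i\sin r_i$, where $r_i\in[R,\pi/2]$. Then some nonempty $J$ with $|J|\le k$ satisfies*

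$$\Gamma\Big(\bigcup_{i\in J}H_{p_i}\Big)\ge\frac12+\frac R\pi+\xi h,\qquad h=\min\Big\{R,\ \max_{i\in J}(r_i-R)\Big\}.$$

*Proof.* Let $\psi_{ij}=\theta(u_i,u_j)$ and $\alpha=\max\psi_{ij}$. Since $0\in\operatorname{conv}\{u_i\}$, we have $\alpha\ge\pi/2$, and every vector has a nonpositive inner product with some $u_i$.

**Case 1: $R\le\pi/4$ or $\alpha\ge\pi-\beta/4$.** Label the vectors so that $\psi_{12}=\alpha$ and $u_3\cdot(u_1+u_2)\le0$, allowing a repeated vector. Then $\psi_{13}+\psi_{23}\ge\pi$, and both angles are at most $\alpha$. Take $J=\{1,2,3\}$ and write $\theta_{ij}=\theta(p_i,p_j)$. Three signs that are not all equal contain exactly two unequal pairs. By this and symmetry,

$$\Gamma(H_{p_1}\cup H_{p_2}\cup H_{p_3})=\frac12+\frac{\theta_{12}+\theta_{13}+\theta_{23}}{4\pi}. \tag{4}$$

Define $\vartheta(\psi)=2\arcsin(\sin R\,\sin(\psi/2))$ on $[0,\pi]$. Its derivative

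$$\vartheta'(\psi)=\frac{\sin R\,\cos(\psi/2)}{(\cos^2R+\sin^2R\,\cos^2(\psi/2))^{1/2}}$$

is nonnegative and decreasing. Since $\psi_{13}\in[\pi-\alpha,\alpha]$ and $\psi_{23}\ge\pi-\psi_{13}$, concavity gives

$$\vartheta(\psi_{12})+\vartheta(\psi_{13})+\vartheta(\psi_{23})\ge2\vartheta(\alpha)+\vartheta(\pi-\alpha). \tag{5}$$

We claim that the right side is at least $4R$. It is concave in $\alpha\in[\pi/2,\pi]$ and equals $4R$ at $\alpha=\pi$. At $\alpha=\pi/2$ it equals $6\arcsin(\sin R/\sqrt2)$. This is at least $4R$ when $R\le\pi/4$, because $\sin R/\sqrt2-\sin(2R/3)$ is concave on $[0,\pi/4]$ and vanishes at both ends. If instead $a=\pi-\alpha\le\beta/4$, then

$$2R-\vartheta(\alpha)\le a\,\vartheta'(\alpha)\le\frac{a^2\sin R}{2\cos R}\le\frac{a\sin R}4,\qquad \vartheta(a)\ge\frac{a\sin R}2 .$$

This proves the claim.

Next, the spherical law of cosines gives

$$\sin^2\frac{\theta_{ij}}2=\sin^2\frac{r_i-r_j}2+\sin r_i\,\sin r_j\,\sin^2\frac{\psi_{ij}}2,$$

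so $\theta_{ij}\ge\vartheta(\psi_{ij})$ for every pair. Let $i\in J$ have the largest $r_i$. Some $j\in J$ has $\psi_{ij}\ge\pi/2$. Put $\Delta=\theta_{ij}-\vartheta(\psi_{ij})$. Concavity of the cosine gives $\sin r_i-\sin R\ge\frac h2\cos R$. Using $\sin^2s-\sin^2t\le s^2-t^2$ for $0\le t\le s\le\pi/2$, and $\vartheta\le2R$, we obtain

$$\frac{\Delta(\Delta+4R)}4\ge\sin^2\frac{\theta_{ij}}2-\sin^2\frac{\vartheta(\psi_{ij})}2\ge\frac{h\cos R\,\sin R}4\ge\frac{h\beta R}{4\pi}.$$

Hence either $\Delta>R\ge h$ or $\Delta\ge\beta h/(5\pi)$. In both cases $\Delta\ge\beta h/16$. By (4) and (5), the union has measure at least $1/2+R/\pi+\beta h/(64\pi)$.

**Case 2: $R>\pi/4$ and $\alpha<\pi-\beta/4$.** Draw $k$ indices independently from convex weights that represent $0$. The average $\bar u$ of the drawn vectors has $\mathbb E\|\bar u\|_2^2=1/k$. So we can fix a multiset $J$ of size $k$ with $\|\bar u\|_2\le k^{-1/2}\le1/8$.

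For $x\sim\Gamma$, put $t=c\cdot x$ and $M=\max_{j\in J}u_j\cdot x$, which are independent. If $x$ lies in no $H_{p_j}$ and $M>0$, then $t<0$ and $M\le|t|\cot R$. With $F(s)=\Pr[0<M\le s]$, it follows that

$$1-\Gamma\Big(\bigcup_{j\in J}H_{p_j}\Big)\le\Pr[M\le0]+\tfrac12\,\mathbb E\,F(|t|\cot R). \tag{6}$$

We bound $F$ in two ways. First,

$$F(s)\le G(s):=\Pr[|g|\le s]. \tag{7}$$

To see this, partition the space, up to a null set, according to which of the distinct vectors $u_j$ attains $M$. The cell of $u_j$ is preserved by adding positive multiples of $u_j$, since $u_j\cdot(u_j-u_i)\ge0$. On each line parallel to $u_j$, the part of this cell where $M>0$ is therefore empty or a half-line on which $u_j\cdot x$ exceeds some $b\ge0$. Now (7) follows from $\Pr[g\le s\mid g>b]\le\Pr[g\le s\mid g>0]=G(s)$.

Second, for every $s>0$,

$$\Pr[M\le s]\le\frac{12000\,s^2}\beta+\frac1{ks^2}. \tag{8}$$

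The last term bounds $\Pr[\bar u\cdot x<-s]$. Suppose that $M\le s$ and $\bar u\cdot x\ge-s$. The numbers $s-u_j\cdot x$ are nonnegative with average at most $2s$, so $|u_j\cdot x|\le15s$ for at least $7/8$ of the $j\in J$. For each $i\in J$, the bound $u_i\cdot\bar u\le1/8$ forces $u_i\cdot u_j\le1/2$ for at least $1/4$ of the $j\in J$. Thus at least $\frac78\cdot\frac18\ge\frac1{10}$ of the ordered pairs satisfy both $u_i\cdot u_j\le1/2$ and $|u_i\cdot x|,|u_j\cdot x|\le15s$. A fixed pair with $u_i\cdot u_j\le1/2$ has $\sin\psi_{ij}\ge\beta/8$, so it meets the second condition with probability at most $(30s)^2\cdot4/(\pi\beta)\le1200s^2/\beta$. Markov's inequality gives (8).

Put $s_0=\beta/(5\cdot10^5)$ and take $C_0$ large. For $s\in[s_0,2s_0]$, (8) gives $F(s)\le s_0/5$, whereas $G(s)\ge s_0/2$. Since $1\le\tan R\le2/\beta$, the variable $|t|\cot R$ falls in this interval with probability at least $s_0/4$. Also, (8) with $s=k^{-1/4}$ gives $\Pr[M\le0]\le s_0^2/64$. Finally, $\frac12\mathbb E\,G(|t|\cot R)=\frac12-\frac R\pi$. Together with (7), these facts bound the right side of (6) by

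$$\frac{s_0^2}{64}+\frac12-\frac R\pi-\frac{s_0^2}{32}.$$

The surplus is therefore at least $s_0^2/64\ge s_0^2h/128$. A sufficiently small $c_0$ covers both cases. ∎

### A.2 Two Gaussian estimates

**Lemma 2.** *If $\theta(p,w_0)\le2\delta$, then $H_p\cap\{w_0\cdot x<-L\delta\}$ and $\{w_0\cdot x>L\delta\}\setminus H_p$ each have Gaussian measure at most $\gamma\delta/4$.*

*Proof.* By symmetry it suffices to treat the first set. If $\delta\ge1/4$, its measure is at most $e^{-L^2/32}=\gamma/16\le\gamma\delta/4$. If $\delta<1/4$, then $\tan\theta(p,w_0)\le3\delta$, and the measure is at most

$$\frac1{\sqrt{2\pi}}\int_{L\delta}^\infty\Pr\Big[g>\frac s{3\delta}\Big]ds\le\delta e^{-L^2/18}\le\frac{\gamma\delta}4. \qquad ∎$$

**Lemma 3.** *Let $T=2\pi L$. There is a polynomial $f\ge0$ of degree $2m$ with $\mathbb Ef(g)=1$, $\mathbb Ef(g)^2\le9^m$ and $\mathbb E[f(g)\mathbf 1\{g\le T\}]\le\chi$.*

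*Proof.* Let $q(g)=(1+g/\sqrt m)^m$ and $f=q^2/\mathbb Eq^2$. Hypercontractivity gives $\mathbb Eq^4\le9^m(\mathbb Eq^2)^2$ (O'Donnell, 2014).

On $[-\sqrt m,T]$ we have $q^2\le e^{2T\sqrt m}\le e^{0.2m}$. For $g<-\sqrt m$, the inequality $y-1\le e^{y-2}$ gives $q^2\le e^{-2\sqrt m\,g-4m}$, which has expectation at most $1$. On the other hand, $\mathbb Eq^2\ge4^m\Pr[g\ge\sqrt m]\ge e^{0.8m}$, as $m>10^5$. Hence

$$\mathbb E[f(g)\mathbf 1\{g\le T\}]\le2e^{-0.6m}\le e^{-L^2}\le\frac{e^{-L^2/32}}{6L}=\chi. \qquad ∎$$

### A.3 The refinement step

Put $U=9^m/\chi$ and $\tau=\gamma\delta_0/(16U)$. Let $\mathcal B$ be the class of intersections of at most $k+4$ sets of the form $\{Q>0\}$ or $\{Q\ge0\}$, where $Q$ is a polynomial of degree at most $2m$. Its VC dimension is $O(k\log k\,(d+1)^{2m})$ (Blumer et al., 1989).

For a class of VC dimension $v$, all empirical frequencies are within $\tau$ of their probabilities with probability at least $1-\rho$ once $N\ge C(v+\log(2/\rho))/\tau^2$ (Devroye and Lugosi, 2001). Apply this to the simulated points and to the events "example $i$ is clean and $y_ix_i\in B$". For $N$ as in Theorem 1, with probability at least $1-\rho$,

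$$\mu(B)\ge\Gamma(B\cap H_w)-\tau\quad\text{and}\quad|\hat\Gamma(B)-\Gamma(B)|\le\tau\qquad\text{for all }B\in\mathcal B. \tag{9}$$

We assume (9) from now on. In particular, $D(B)\le\Gamma(B\setminus H_w)+\tau$ for $B\in\mathcal B$. Since (9) is uniform, it applies to sets that depend on the data.

Call an intersection $B$ of at most $k$ halfspaces a *witness* for the cap $(w_0,\delta)$ if

$$D(B)\ge\gamma\delta\qquad\text{and}\qquad\Gamma(B\cap\{w_0\cdot x<-L\delta\})\le\gamma\delta/4 .$$

**Lemma 4.** *If $\delta_0<\delta\le\pi/2$, the cap $(w_0,\delta)$ contains $w$, and $B$ is a witness for it, then one of the caps returned by the refinement contains $w$.*

*Proof.* Write $w=(w\cdot w_0)w_0+u+\sigma v$. Here $u\in V\cap w_0^\perp$ has $\|u\|_2\le\delta$, the vector $v\in V^\perp$ has unit length, and $0\le\sigma\le\sin\delta$. We first show that

$$\operatorname{dist}(w,W)\le\Big(1-\frac1{2K}\Big)\sin\delta. \tag{10}$$

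This is immediate if $\sigma\le\frac12\sin\delta$ or $W=\mathbb R^d$, so assume otherwise. Then $\sigma>\delta/\pi$.

*The deficit lies in the band.* The part of $B$ where $w_0\cdot x<-L\delta$ has deficit at most $\gamma\delta/4$. By Lemma 2 and (9), the part where $w_0\cdot x>L\delta$ has deficit at most $\gamma\delta/4+\tau\le\gamma\delta/2$. Consequently,

$$\mu(S)\le\Gamma(S)-\gamma\delta/4,\qquad\Gamma(S)\le L\delta. \tag{11}$$

*The fit is bounded.* The maximum of (2) is nonnegative, so $\|P\|^2\le2\lambda\mu(S)/\delta\le2\lambda L$. Hence $\{P\ge\lambda\}$ has Gaussian measure at most $2L/\lambda$. Moreover, by the definition of $P$, every polynomial $Q$ of degree at most $2m$ on $V^\perp$ satisfies

$$\mathbb E[PQ]=\frac1\delta\int_S\omega\,Q(z)\,d\mu. \tag{12}$$

Taking $Q=1$ gives $\mathbb EP\le\Gamma(S)/\delta-\gamma/4$.

*The fit depends on $v$.* Take $Q(z)=f(v\cdot z)$ with $f$ from Lemma 3. Recall that $\omega=1$ on $\{P<\lambda\}$. Apply (9) to the sets $S\cap\{P<\lambda\}\cap\{Q>s\}$ and integrate over $s\in[0,U]$. Then (12) yields

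$$\delta\,\mathbb E[PQ]\ge\int_{S\cap\{P<\lambda\}\cap H_w}\min(Q,U)\,d\Gamma-U\tau. \tag{13}$$

Let $S_0=S\cap\{u\cdot x\ge-L\delta\}$. Since $u\perp w_0$,

$$\Gamma(S\setminus S_0)\le L\delta e^{-L^2/2}\le\gamma\delta/32 .$$

On $S_0$ we have $w\cdot x\ge-2L\delta+\sigma\,v\cdot z$, which is positive when $v\cdot z>T$. The set $S_0$ depends only on the projection of $x$ on $V$, which is independent of $z$. Furthermore,

$$\mathbb E[Q\mathbf 1\{v\cdot z\le T\}]\le\chi,\qquad\mathbb E[Q\mathbf 1\{P\ge\lambda\}]\le3^m\sqrt{2L/\lambda}=\chi,\qquad\mathbb E(Q-U)_+\le9^m/U=\chi .$$

The integral in (13) is thus at least $\Gamma(S_0)(1-3\chi)$, and by (11) this is at least $\Gamma(S)-\gamma\delta/16$. As $U\tau\le\gamma\delta/16$, we get $\mathbb E[PQ]\ge\Gamma(S)/\delta-\gamma/8$. Since $\mathbb EQ=1$, it follows that $\operatorname{Cov}(P,Q)\ge\gamma/8$.

*The direction is found.* By Jensen's inequality, the Gaussian Poincaré inequality and Cauchy–Schwarz,

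$$v^\top Av=\mathbb E(\partial_vP)^2\ge\operatorname{Var}\big(\mathbb E[P\mid v\cdot z]\big)\ge\frac{\operatorname{Cov}(P,Q)^2}{\operatorname{Var}Q}\ge\zeta:=\frac{\gamma^2}{64\cdot9^m}.$$

The Hermite expansion gives $\operatorname{tr}A\le2m\|P\|^2\le\Theta:=4m\lambda L$. Since $K\ge2\Theta/\zeta$, all but the top $K$ eigenvalues of $A$ are at most $\zeta/2$. If $\Pi$ projects on the top $K$ eigenvectors, then $\zeta\le\Theta\|\Pi v\|_2^2+\zeta/2$, so $\|\Pi v\|_2^2\ge1/K$. Therefore $\operatorname{dist}(w,W)\le\sigma\sqrt{1-1/K}$, which proves (10).

Let $w'$ be the normalized projection of $w$ on $W$. By (10) and concavity of the sine, $\theta(w,w')\le(1-\frac1{2K})\delta$. Since $w_0\in W$, we have $w_0\cdot w'\ge w_0\cdot w\ge\cos\delta$, so $w'$ lies in the cap. A net point within $\delta/(4K)$ of $w'$ is within $(1-\frac1{4K})\delta$ of $w$. ∎

### A.4 Proof of Theorem 1

We show that, under (9), some cap in the list always contains $w$ and Step 4 always finds a cell. The first property holds initially.

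**Step 1.** Here $\delta_i\ge R/2>\delta_0$ and $\eta_*\le2\delta_i/\pi$. By (1), $D(B)\ge\Phi(L\delta_i)-\frac12-\eta_*$. If $\delta_i\le1/4$, concavity gives

$$\Phi(L\delta_i)-\tfrac12\ge4\delta_i\big(\Phi(1)-\tfrac12\big)\ge1.36\,\delta_i\ge\eta_*+\gamma\delta_i .$$

If $\delta_i>1/4$, then $D(B)\ge\beta/2-\gamma/16\ge\gamma\pi/2\ge\gamma\delta_i$. So $B$ is a witness, and Lemma 4 applies.

**Step 2.** If the estimator stops here, then $\theta(\hat w,w_i)\le R-\delta_i$ for all $i$. Since some cap contains $w$, we get $\theta(\hat w,w)\le R$. The error is at most $R/\pi=\eta_*+\varepsilon$.

**Step 3.** We verify the hypotheses of Lemma 1. Suppose first that the minimizer $c$ has norm greater than $1$, and put $\hat c=c/\|c\|_2$. For $i\in I$,

$$0<\hat c\cdot w_i=\frac{\cos(R-\delta_i)}{\|c\|_2}<\cos(R-\delta_i).$$

Thus $w_i=\hat c\cos s_i+u_i\sin s_i$, with $s_i\in(R-\delta_i,\pi/2)$ and a unit vector $u_i\perp\hat c$. By the Karush–Kuhn–Tucker conditions, $c$ is a nonnegative combination of the $w_i$, $i\in I$. Projecting on $\hat c^\perp$ shows that $0\in\operatorname{conv}\{u_i\}$. The vector $p_i$ has the form required in Lemma 1, with $r_i=\min\{\pi/2,\,s_i+2\delta_i\}$.

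If the constraints are infeasible, no vector has a positive inner product with every $w_i$, so $0\in\operatorname{conv}\{w_i\}$. We then apply Lemma 1 in $\mathbb R^{d+1}$ with $c=e_{d+1}$, $u_i=w_i$ and $r_i=\pi/2$.

In both cases $\theta(p_i,w_i)\le2\delta_i$. Moreover, since $\delta_i<R/2<1$,

$$r_i-R\ge\min\{\delta_i,\ \pi/2-R\}\ge\beta\delta_i/2 .$$

**Step 4.** Let $J$ be given by Lemma 1, and put $\delta_J=\max_{j\in J}\delta_j$. Then $\xi h\ge\xi\beta\delta_J/2=k\gamma\delta_J$. By Lemma 1 and (1),

$$D\Big(\bigcup_{j\in J}H_{p_j}\Big)\ge\varepsilon+k\gamma\delta_J .$$

The cells of $J$ partition this union. If none of them satisfied (3), then (9) would bound the same deficit by $k(\gamma\delta_J+3\delta_0)=k\gamma\delta_J+3\varepsilon/4$. Hence a cell is found.

Any cell $B\subset H_{p_j}$ that satisfies (3) has $D(B)\ge\gamma\delta_j+\delta_0$. By Lemma 2, it is a witness for cap $j$. If $\delta_j>\delta_0$, Lemma 4 shows that $w$ remains covered. If $\delta_j\le\delta_0$, the deleted cap does not contain $w$. Otherwise we would have $\theta(p_j,w)\le3\delta_0$, and so

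$$D(B)\le\Gamma(H_{p_j}\setminus H_w)+\tau\le\frac{3\delta_0}{2\pi}+\tau<\delta_0 .$$

**Running time.** Only caps of radius above $\delta_0$ are refined, and each refinement multiplies the radius by $1-\frac1{4K}$. All caps that are ever created therefore lie in two trees of depth $O(K\log(1/\delta_0))$ and branching at most $(CK)^{k+K+1}$. Their number is $n\le(2/\varepsilon)^{(2/\beta)^{O(1)}}$. Each iteration other than the last removes a cap. It inspects at most $k(n+1)^k$ cells and solves quadratic programs and an eigenproblem of size polynomial in $N$ and $n$. This gives the stated bound. ∎

## Appendix B: Proof of Theorem 2

**A moment-matching function.** For each $j\ge1$, we construct a function $\psi$ that equals $1$ on $(0,\infty)$, is bounded by $C^j$, and satisfies $\mathbb E[\psi(g)Q(g)]=0$ for all polynomials $Q$ of degree at most $j$. By the Hahn–Banach theorem in $L^1$, it suffices to prove

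$$\mathbb E[|Q|\mathbf 1\{g>0\}]\le C^j\,\mathbb E[|Q|\mathbf 1\{g\le0\}]. \tag{14}$$

Let $\max_{[-\sqrt j,0]}|Q|=1$. Chebyshev's extremal inequality gives $|Q(g)|\le(2+4g/\sqrt j)^j\le2^je^{2\sqrt j\,g}$ for $g>0$, and Markov's inequality for polynomials gives $|Q'|\le2j^{3/2}$ on $[-\sqrt j,0]$ (Borwein and Erdélyi, 1995). The first bound shows that the left side of (14) is at most $(2e^2)^j$. By the second, $|Q|\ge1/2$ on a subinterval of $[-\sqrt j,0]$ of length $j^{-3/2}/4$, where the Gaussian density is at least $e^{-j/2}/\sqrt{2\pi}$. This proves (14).

**The hard distributions.** Let $b=\frac12-\eta_*\in[\beta/2,\beta]$ and $j=\lfloor\log(1/\beta)/(2\log C)\rfloor$. Let $\nu_0$ be the law of a Gaussian $x$ with an independent fair label $y$, and put

$$\ell_w(x,y)=\frac b{1-b}\,\psi(y\,w\cdot x),\qquad\nu_w=(1+\ell_w)\,\nu_0 .$$

For small $\beta$ we have $|\ell_w|\le1$, so $\nu_w$ is a probability measure. On $\{y\,w\cdot x>0\}$ its density is $1/(1-b)=2(1-\eta)$. The clean distribution has density $2$ on this set and $0$ elsewhere. Hence $\nu_w$ arises from the target $w$ under malicious noise of rate $\eta$. The Hermite expansion of $\psi$ starts at degree $j+1$, so $|\mathbb E_{\nu_0}\ell_w\ell_{w'}|\le|w\cdot w'|^{j+1}$.

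**Counting.** A random choice gives $n=e^{\Omega(\sqrt d)}$ unit vectors with pairwise inner products at most $d^{-1/4}$ in absolute value. We use the following fact. Suppose that functions $f_i$ have norm at most $1$ and pairwise inner products at most $\kappa$ in absolute value. Then a function of norm at most $1$ has inner product at least $\sqrt{2\kappa}$ in absolute value with at most $1/\kappa$ of them. Indeed, $s$ such indices give $s\sqrt{2\kappa}\le\|\sum\pm f_i\|\le\sqrt{s+s^2\kappa}$.

Put $\kappa=d^{-(j+1)/4}$. Consider an algorithm with at most $\sqrt n$ queries, each of tolerance at least $\sqrt{2\kappa}$, and fix its internal randomness. Answer every query according to $\nu_0$. These answers are valid for all but $\sqrt n/\kappa=o(n)$ of the targets, and they lead to a single hypothesis.

The functions $\operatorname{sign}(w\cdot x)$ have pairwise correlations at most $d^{-1/4}$ in absolute value. By the same fact, the mean prediction of this hypothesis has correlation below $\sqrt2\,d^{-1/8}$ with all but $d^{1/4}$ of them. For all but $o(n)$ targets, its error is thus at least $\frac12-d^{-1/8}$, which exceeds $\eta_*+\beta/4$ for large $d$. Averaging over the internal randomness yields a target on which the algorithm succeeds with probability $o(1)$. Since $\sqrt{2\kappa}\le d^{-c\log(1/\beta)}$ for a suitable $c>0$, the theorem follows. ∎
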